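# Exact minimax rates for excess mass estimation in the density model

Claude

*Autonomous unpublished manuscript*

**Abstract:** We determine the minimax rate for estimating the excess mass of a bounded density on $[0,1]^d$ over every Besov class $B^s_{p,q}$ with $s>0$ and $1\le p,q\le\infty$. The loss is taken at a fixed level or in $\mathbb L_r$ over the levels, $2\le r\le\infty$. The known rate $(n\log n)^{-s/(2s+d)}$ is optimal for the pointwise and uniform losses if and only if $p<\infty$. On Hölder classes the optimal rate is smaller by the factor $(\log n)^{-d/(2s+d)}$. For the $\mathbb L_2$ loss it is smaller by a power of $n$. The same method gives the exact rate for the $\mathbb L_1$ norm of a Hölder signal in white noise, closing the gap left by Lepski, Nemirovski and Spokoiny.

## 1. Introduction

We observe independent vectors $X_1,\dots,X_n$ with unknown density $f$ on $\mathbb K=[0,1]^d$. The quantity to be estimated is the excess mass
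$$\mathcal E(\nu)=\int_{\mathbb K}(f(x)-\nu)_+\,dx,\qquad \nu\ge0 .$$
It underlies tests of multimodality and estimators of density contour clusters [9, 11, 12]. The value $\mathcal E(1)$ is the total variation distance from $f$ to the uniform density.

Butucea, Mougeot and Tribouley [3] treated $\mathcal E(\nu)$ as an integrated functional of $f$. For Besov densities bounded above and away from zero, their Theorem 3.1 gives the rate $(n\log n)^{-s/(2s+d)}$ for the pointwise, uniform and $\mathbb L_2$ losses. No matching lower bound was known. They report one in the white noise model, for $d=1$, which is smaller by the factor $(\log n)^{-1/(2s+1)}$.

Smooth integrated functionals are well understood [1, 2]. The basic nonsmooth example is the $\mathbb L_1$ norm of a signal in white noise. For Hölder signals, Lepski, Nemirovski and Spokoiny [10] obtained the upper bound $(n\log n)^{-s/(2s+1)}$ and a lower bound differing from it by a logarithmic factor. Building on Cai and Low [4], Han, Jiao and Mukherjee [6] proved that this upper bound is sharp on $B^s_{p,\infty}$ for every $p<\infty$. They left the Hölder case $p=\infty$ open, and expected the upper bound to be sharp there as well. Related results concern the entropy of a density [8] and the simultaneous estimation of symmetric functionals of a discrete distribution [7].

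In this paper we find the exact rate for all the classes and losses of [3], without assuming that $f$ is bounded away from zero. The pointwise rate for $p<\infty$ is the density counterpart of [6]. To our knowledge, the Hölder upper bound and the rates for integrated losses are new. In particular, the expectation expressed in [6] is false: it is the upper bound of [10] that can be improved.

As in [10, 3], we use a Fourier expansion and remove the bias of each plugged-in exponential. We also use Poisson sampling as in [13], and a classical first order correction as in [2]. The lower bounds rely on moment matching [10, 4], with priors having a small $p$-th moment as in [6]. The gains come from two further devices. Each frequency receives its own resolution level, and the contribution of the finer levels is recovered by analytic extrapolation.

Section 2 describes the procedure and Section 3 states the rates. Section 4 treats the white noise model. Section 5 contains the proofs.

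## 2. Excess mass estimation procedure

Let $\mathrm{mod}(f,h)_p$ be the $\mathbb L_p(\mathbb K)$ modulus of smoothness of order $\lfloor s\rfloor+1$, and put
$$|f|_{s,p,q}=\big\|\big(2^{js}\,\mathrm{mod}(f,2^{-j})_p\big)_{j\ge0}\big\|_{\ell_q}.$$
For $L>0$ and $R>1$, let $\mathcal F$ be the class of densities on $\mathbb K$ with $f\le R$ and $|f|_{s,p,q}\le L$. After rescaling, such classes contain those of [3] on any fixed box. The case $p=q=\infty$ is the Hölder–Zygmund class.

Throughout, $\ell=\log n$ and $n$ is large. The positive constants $c,C$ do not depend on $n$, on $f$ or on the frequency $k$. For a complex random variable, $\mathrm{sd}(Z)^2=E|Z-EZ|^2$.

### 2.1. Expansion of the functional

Put $\omega_k=\pi k/R$. For $u,\nu\in[0,R]$,
$$\min(u,\nu)-\frac{u\nu}R=\frac2R\sum_{k\ge1}\frac{\sin(\omega_ku)\sin(\omega_k\nu)}{\omega_k^2}.$$
Since $(u-\nu)_+=u-\min(u,\nu)$ and $\int f=1$, we get
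$$\mathcal E(\nu)=1-\frac\nu R-\frac2R\sum_{k\ge1}\theta_k\frac{\sin(\omega_k\nu)}{\omega_k^2},\qquad \theta_k=\operatorname{Im}\phi_k,\qquad \phi_k=\int e^{i\omega_kf}.\tag{2.1}$$

### 2.2. Approximation of the density $f$

Fix an integer $D>s$. Let $P_j$ be the orthogonal projection onto the functions that are polynomials of degree less than $D$ on each dyadic cube of level $j$, that is, of side $2^{-j}$. Put $f_j=P_jf$.

The kernel $P_j(x,y)$ vanishes unless $x$ and $y$ lie in the same cube. It satisfies $\|P_j(x,\cdot)\|_2^2\le C2^{jd}$ and $\|P_j(x,\cdot)\|_1\le C$, where $C$ depends only on $d$ and $D$. The standard estimate for local polynomial approximation [5] gives
$$\varepsilon_j:=2^{js}\|f-f_j\|_p,\qquad \|(\varepsilon_j)\|_{\ell_q}\le CL.\tag{2.2}$$

### 2.3. Unbiased plug-in

Put $\bar n=n/4$. Draw two independent Poisson variables of mean $\bar n$, and take two disjoint subsamples $\Pi,\Pi'$ of these sizes. If the sample is too small, which has probability at most $e^{-cn}$, the final estimator is set to $0$. All our estimators are bounded, so we may treat $\Pi$ and $\Pi'$ as independent Poisson processes of intensity $\bar nf$.

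For a complex kernel $K$, for $z\in\mathbb C$ and for $J\ge j$, define
$$W_K(x)=\prod_{X\in\Pi}\Big(1+\frac{K(x,X)}{\bar n}\Big),\qquad 
\hat C_{j,J}(z)=\frac z{\bar n}\sum_{X\in\Pi'}\big((I-P_J)W_{zP_j}\big)(X).$$
By Lemma 5.1 below, these are unbiased estimators of $e^{Kf(x)}$ and of $z\int e^{zf_j}(f-f_J)$.

### 2.4. Extrapolation

For an entire function $G$, write $[G]_M=\sum_{l=0}^MG^{(l)}(0)/l!$ for its Taylor polynomial evaluated at $1$. Given $k$, $j$ and $M\geq 0$, put
$$P_{j,t}=P_j+\sum_{l=1}^Mt^l(P_{j+l}-P_{j+l-1}),\qquad \hat F(t)=\int W_{i\omega_kP_{j,t}}(x)\,dx .$$
For $\iota\in\{0,1\}$, we estimate $\phi_k$ by
$$\hat\phi_k=[\hat F]_M+\iota\,\hat C_{j,j+M}(i\omega_k).\tag{2.3}$$

The idea is as follows. At $t=1$ we have $P_{j,t}=P_{j+M}$, and $\hat F(1)$ is far too noisy. On the circle $|t|=2^{-d}$, it is no noisier than at level $j$. When $f$ is Hölder, $E\hat F$ is controlled on a disc of radius larger than $1$. Its value at $1$ can therefore be recovered from the small circle.

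### 2.5. Estimator of the excess mass

The loss is the norm $\|\cdot\|_r$ of $\mathbb L_r[0,R]$, with $2\le r\le\infty$. For the pointwise loss we use the estimator designed for $r=\infty$. Put
$$\kappa=1+\frac1r,\qquad \gamma=p\Big(1+\frac{2s}d\Big).$$
Let $\epsilon>0$ be a small constant depending only on $d,D,R$, fixed in Section 5.2. There are two cases.

- In the *regular case* $s>d/(2r)$, which includes $r=\infty$, take $\iota=0$ and $\lambda_k=1+\epsilon\log k$.
- In the *rough case* $s\le d/(2r)$, take $\iota=1$ and $\lambda_k=1+\epsilon\log n$.

For $k\le\sqrt n$, use (2.3) with
$$j=j_k=\max\{j\ge0:\ 2^{jd}\le n\lambda_k/k^2\},\qquad M=M_k=\begin{cases}0,&p<\infty,\\ \lceil\lambda_k\rceil,&p=\infty.\end{cases}\tag{2.4}$$

There is one exception. Suppose that $\gamma<\kappa$ and $k\le\ell/T$, where $T$ is a large constant. Put $\alpha=sp/d$ and $\tau=\ell/k$. Let $j$ be the largest integer with $2^{jd}\le(n/\ell)\tau^{0.6/\alpha}$, and let $M=\lceil1.2\,\alpha\ell/\log\tau\rceil$. We then take
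$$\hat\phi_k=\big[t\mapsto\hat\Lambda(i\omega_kt)\big]_M,\qquad \hat\Lambda(z)=\int W_{zP_j}+\hat C_{j,j}(z).\tag{2.5}$$

Finally, let $\hat\theta_k$ be the point of $[-1,1]$ nearest to $\operatorname{Im}\hat\phi_k$ for $k\le\sqrt n$, and let $\hat\theta_k=0$ for $k>\sqrt n$. The estimator $\hat{\mathcal E}$ is (2.1) with $\hat\theta_k$ in place of $\theta_k$.

## 3. Bounds and convergence properties

### 3.1. Expansion of the estimation error

Let $r'$ be the conjugate exponent of $r$. Put $\bar r=r$ if $r<\infty$, and $\bar r=1$ if $r=\infty$.

**Proposition 3.1.** *Let $1\le N\le\sqrt n$, $B_k=|E\hat\phi_k-\phi_k|$ and $S_k=\mathrm{sd}(\hat\phi_k)$. Then*
$$E\|\hat{\mathcal E}-\mathcal E\|_r\le C\Big[N^{-\kappa}+\Big(\sum_{k\le N}\frac{(k^{-\kappa}B_k)^{\bar r}}k\Big)^{1/\bar r}+\Big(\sum_{k\le N}(k^{-2}S_k)^{r'}\Big)^{1/r'}\Big].$$

We call these three terms the approximation term, the bias term and the stochastic term. The integer $N$ enters only the analysis.

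### 3.2. Minimax rates

Define
$$\delta_n=\begin{cases}(n\log n)^{-\frac s{2s+d}},&p<\infty,\\[2pt] (n\log n)^{-\frac s{2s+d}}\,(\log n)^{-\frac d{2s+d}},&p=\infty,\end{cases}$$
and
$$v_n(r)=\begin{cases}\delta_n^\kappa+n^{-1/2},&\gamma>\kappa,\\[2pt] \delta_n^\kappa\,(\log n)^{(1/r-p/q)_+},&\gamma=\kappa,\\[2pt] \delta_n^\gamma\,(\log n)^{\gamma-\kappa},&\gamma<\kappa.\end{cases}$$
In particular, $v_n(\infty)\asymp\delta_n$ for all $s,p,q$.

A pointwise lower bound can hold only at levels that the class is able to reach. Call $\nu$ *admissible* if some smooth density $f_0$, with $0<f_0<R$ on $\mathbb K$ and $|f_0|_{s,p,q}<L$, equals $\nu$ on a cube. The level $1$ is always admissible. Any given $\nu\in(0,R)$ is admissible once $L$ is large enough.

**Theorem 3.1.** *Let $s>0$, $1\le p,q\le\infty$, $L>0$ and $R>1$. For every $2\le r\le\infty$,*
$$\inf_{\tilde{\mathcal E}}\sup_{f\in\mathcal F}E_f\|\tilde{\mathcal E}-\mathcal E\|_r\asymp v_n(r).$$
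*For every admissible $\nu$,*
$$\inf_{\tilde{\mathcal E}}\sup_{f\in\mathcal F}E_f|\tilde{\mathcal E}(\nu)-\mathcal E(\nu)|\asymp\delta_n .$$
*The estimator $\hat{\mathcal E}$ attains these rates. In the regular case, and so for the pointwise and uniform losses, it depends only on $d,D,R$ and on whether $p$ is finite. It is thus adaptive in $s<D$, $q$ and $L$.*

For example, take $r=2$ and $p\ge3/2$. The rate is $\delta_n^{3/2}$ for $s<d$, and it is parametric for $s\ge d$. The bound of [3] for this loss is $(n\log n)^{-s/(2s+d)}$.

The densities used in the lower bounds stay away from zero, so assuming a small positive lower bound on $f$ does not improve the rates. We do not identify sharp constants, and we do not treat $r<2$.

## 4. The $\mathbb L_1$ norm in the white noise model

Suppose now that we observe $dY=f\,dx+n^{-1/2}dB$ on $\mathbb K$, where $B$ is a Brownian sheet. Let $\mathcal H$ be the class of real functions with $\|f\|_\infty\le R$ and $|f|_{s,\infty,\infty}\le L$, or a classical Hölder ball of smoothness $s$.

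**Theorem 4.1.** *For every $s>0$,*
$$\inf_{\tilde T}\sup_{f\in\mathcal H}\Big(E_f\big(\tilde T-\|f\|_1\big)^2\Big)^{1/2}\asymp n^{-\frac s{2s+d}}(\log n)^{-\frac{s+d}{2s+d}} .$$
*The same holds for the mean absolute error.*

For $d=1$ this is the problem of [10]. The rate has the order of the lower bound for the excess mass reported in [3]. The new part is the upper bound.

## 5. Proofs

### 5.1. Proof of Proposition 3.1

For $2\le r<\infty$, the Hausdorff–Young and Hardy–Littlewood–Paley inequalities [14, Chapter XII] state that
$$\Big\|\sum_ka_k\sin(\omega_k\cdot)\Big\|_r\le C\min\Big\{\Big(\sum_k|a_k|^{r'}\Big)^{1/r'},\Big(\sum_k|a_k|^rk^{r-2}\Big)^{1/r}\Big\}.$$
For $r=\infty$ we use the bound $\sum|a_k|$ in place of both.

For $k\le N$, write $\hat\theta_k-\theta_k=e_k+e'_k$ with $|e_k|\le B_k$ and $|e_k'|\le|\hat\phi_k-E\hat\phi_k|$. For $k>N$, put $e_k=\hat\theta_k-\theta_k$ and $e'_k=0$, so that $|e_k|\le2$.

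Apply the second inequality to $e_k/\omega_k^2$, noting that $k^{-2r}k^{r-2}=k^{-\kappa r-1}$. This gives the approximation and bias terms. Apply the first inequality to $e_k'/\omega_k^2$. Since $r'\le2$, Jensen's inequality gives the stochastic term. ∎

### 5.2. Proof of the upper bounds in Theorem 3.1

We use two lemmas, proved in Section 5.5. Put
$$V(K)=\sup_x\exp\Big(2\operatorname{Re}Kf(x)+\frac R{\bar n}\|K(x,\cdot)\|_2^2\Big).$$

**Lemma 5.1.** *Let $K$ be a bounded kernel that vanishes unless $x$ and $y$ lie in the same cube of level $j$. Then $EW_K(x)=e^{Kf(x)}$ and $\mathrm{sd}(\int W_K)^2\le2^{-jd}V(K)$. Moreover,*
$$E\hat C_{j,J}(z)=z\int e^{zf_j}(f-f_J),\qquad \mathrm{sd}(\hat C_{j,J}(z))^2\le R|z|^2(\bar n^{-1}+2^{-jd})\,V(zP_j).$$

**Lemma 5.2.** *Let $\hat G$ be a random entire function whose second moments are locally bounded, and let $G=E\hat G$. Then $E[\hat G]_M=[G]_M$. For every $\rho>1$,*
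$$|G(1)-[G]_M|\le\frac{\rho^{-M}}{\rho-1}\max_{|t|=\rho}|G(t)|,\qquad 
\mathrm{sd}([\hat G]_M)\le\frac{\rho^{M+1}}{\rho-1}\sup_{|t|=1/\rho}\mathrm{sd}(\hat G(t)).$$

#### 5.2.1. Approximation term

Put $\Omega=1/\delta_n$ and $a=1+2s/d$. Then $\Omega^a=(n\ell)^{s/d}$ if $p<\infty$, and $\Omega^a=\ell\,(n\ell)^{s/d}$ if $p=\infty$. By (2.4), $2^{-j_kd}\le2^dk^2/(n\lambda_k)$. Hence, for $k\le\Omega$,
$$\begin{aligned}k2^{-j_ks}&\le C(k/\Omega)^a(\ell/\lambda_k)^{s/d}&&\text{if }p<\infty,\\ k2^{-j_ks}/M_k&\le C(k/\Omega)^a(\ell/\lambda_k)^{1+s/d}&&\text{if }p=\infty.\end{aligned}\tag{5.1}$$
Considering $k\ge\sqrt\Omega$ and $k<\sqrt\Omega$ separately shows that $\ell/\lambda_k\le C(1+\log(\Omega/k))$. Both expressions in (5.1) are therefore at most $C(k/\Omega)^{a'}$, for any fixed $a'<a$. We choose $a'\in(1,a)$. In the regular case $a>\kappa$, and we also require $a'>\kappa$.

If $p<\infty$, take $N=\lfloor\Omega\rfloor$.

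If $p=\infty$, put $u_t=P_{j,t}f-f_j$, with $j=j_k$ and $M=M_k$. By (2.2), $\|f_{j+l}-f_{j+l-1}\|_\infty\le C2^{-(j+l)s}$. Summing a geometric series gives
$$\omega_k\|u_t\|_\infty\le b_k:=C_0\,k2^{-j_ks}\qquad\text{for }|t|\le2^{s/2}.\tag{5.2}$$
Take $N=\lfloor c\Omega\rfloor$, with $c$ so small that (5.1) implies
$$b_k\le\min\{1,(s\log2)/4\}\,M_k\qquad\text{for }k\le N.\tag{5.3}$$

In both cases $N\le\sqrt n$, and the approximation term is $O(\delta_n^\kappa)$. The exceptional frequencies of (2.5) are set aside until Section 5.2.5.

#### 5.2.2. Stochastic term

Let $k\le N$ and $|t|=2^{-d}$. Then
$$\|P_{j,t}(x,\cdot)\|_2\le C\sum_{l\ge0}2^{-ld}\,2^{(j+l)d/2}\le C2^{jd/2}.$$
The real part of $i\omega_kP_{j,t}f$ is zero if $p<\infty$. It is at most $M_k$ if $p=\infty$, by (5.2) and (5.3). With (2.4), this shows that $V(i\omega_kP_{j,t})$ and $V(i\omega_kP_j)$ are at most $e^{C\lambda_k}$.

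Lemma 5.1 and Lemma 5.2, with $\rho=2^d$, now give
$$S_k\le Ck^{1+\iota}n^{-1/2}e^{C_1\lambda_k},$$
where $C_1$ depends only on $d,D,R$. We fix $\epsilon$ by $\eta:=C_1\epsilon=\min\{1/8,\ d/(2D)\}$.

In the regular case, $S_k\le Ck^{1+\eta}n^{-1/2}$. If $\eta<1/r$, the stochastic term is $O(n^{-1/2})$. Otherwise it is at most $Cn^{-1/2}\Omega^{\eta-1/r}\ell$. This is $o(\Omega^{-\kappa})$, because $\eta<d/(2s)$ gives $(1+\eta)s/(2s+d)<1/2$.

In the rough case, $S_k\le Ck^2n^{\eta-1/2}$. The stochastic term is then at most $C\Omega^{-\kappa}\cdot\Omega^2n^{\eta-1/2}$. Here $s\le d/4$, so $\Omega\le n^{1/6}\ell$, and the term is again $o(\Omega^{-\kappa})$.

#### 5.2.3. Bias term for $p=\infty$

Any bound $B_k\le C(k/\Omega)^g$ with $g>\kappa$ makes the bias term $O(\Omega^{-\kappa})$. We establish such a bound.

Drop the index $k$, and put $J=j+M$ and $F=E\hat F$. Then
$$F(t)=\int e^{i\omega f_j}(1+i\omega u_t)+G(t),\qquad G(t)=\int e^{i\omega f_j}\big(e^{i\omega u_t}-1-i\omega u_t\big).$$
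The first integral is a polynomial in $t$ of degree at most $M$. By (5.2), $|G(t)|\le b^2e^b$ for $|t|=2^{s/2}$. Lemma 5.2 and (5.3) give
$$|F(1)-[F]_M|\le Cb^2e^b2^{-sM/2}\le Cb^22^{-sM/4}\le C(b/M)^2.\tag{5.4}$$
Moreover, $F(1)=\int e^{i\omega f_J}$ and $\omega\|f-f_J\|_\infty\le Cb2^{-sM}$.

In the regular case it follows that $B_k\le Cb/M\le C(k/\Omega)^{a'}$, and $a'>\kappa$.

In the rough case we use
$$\big|e^{i\omega f}-e^{i\omega f_J}-i\omega e^{i\omega f_j}(f-f_J)\big|\le\omega^2|f-f_J|\big(|f-f_J|+|f_J-f_j|\big)\le Cb^22^{-sM}.$$
Together with (5.4), this gives $B_k\le C(b/M)^2\le C(k/\Omega)^2$, and $2>\kappa$.

#### 5.2.4. Bias term for $p<\infty$ and $\gamma\ge\kappa$

In the regular case, $B_k\le\omega_k\|f-f_{j_k}\|_1\le C(k/\Omega)^{a'}$, which suffices.

In the rough case, put $\bar p=\min(p,2)$. For real $x$ we have $|e^{ix}-1-ix|\le2|x|^{\bar p}$. Since $\lambda_k\asymp\ell$, (5.1) gives
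$$B_k\le2\omega_k^{\bar p}\|f-f_{j_k}\|_{\bar p}^{\bar p}\le C\varepsilon_{j_k}^{\bar p}(k/\Omega)^{a\bar p}.\tag{5.5}$$
If $\gamma>\kappa$, then $a\bar p>\kappa$, which suffices.

Note that $\gamma\le\kappa$ forces the rough case, with $r<\infty$ and $p<3/2$. Suppose that $\gamma=\kappa$. By (5.5), the $r$-th power of the bias term is at most $C\Omega^{-\kappa r}\sum_{k\le N}\varepsilon_{j_k}^{pr}/k$. For each $j$, the sum of $1/k$ over $\{k:j_k=j\}$ is bounded. Only $O(\ell)$ levels occur, so (2.2) and Hölder's inequality yield
$$\sum_{k\le N}\varepsilon_{j_k}^{pr}/k\le C\ell^{(1-pr/q)_+}.$$
This is the required bound.

#### 5.2.5. The case $\gamma<\kappa$

Here $\gamma=p+2\alpha$, so $\alpha<1/4$. Also $\kappa<p+0.6$ and $(\ell\delta_n)^\gamma=\ell^{p+\alpha}n^{-\alpha}$.

For $\ell/T<k\le N$, (5.5) reads
$$B_k\le C(\ell\delta_n)^\gamma(k/\ell)^\gamma.\tag{5.6}$$

Now let $k\le\ell/T$, so that $T\le\tau\le\ell$. Put $\beta=0.6/\alpha>2.4$. The mean of $\hat\Lambda(z)$ is $\Lambda(z)=\int e^{zf_j}(1+z(f-f_j))$. As in (5.5),
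$$|\Lambda(i\omega_k)-\phi_k|\le Ck^p2^{-jsp}\le C(\ell\delta_n)^\gamma(k/\ell)^{p+0.6}.\tag{5.7}$$
In the next two paragraphs the constants do not depend on $T$.

Since $f$ and $f_j$ are uniformly bounded, $|\Lambda(z)|\le e^{C|z|}$. Apply the first bound of Lemma 5.2 with $\rho=\tau^{0.9}$, for which $\rho\,\omega_k\le C\ell T^{-0.1}$. The error due to the Taylor truncation is at most $n^{-1.08\alpha+CT^{-0.1}}$.

Apply the second bound with $\rho=\tau^{(\beta-1)/2}$. For $|z|=\omega_k/\rho$, both $|z|$ and $|z|^22^{jd}/n$ are at most $C\ell/T$. Lemma 5.1 then gives $\mathrm{sd}(\hat\Lambda(z))\le C\ell^2n^{-1/2+C/T}$. Since $\rho^M\le\ell^\beta n^{0.36-0.6\alpha}$, we obtain
$$S_k\le C\ell^{\beta+2}\,n^{-0.14-0.6\alpha+C/T}.$$

Because $\alpha<1/4$, we have $-0.14-0.6\alpha<-\alpha-0.04$. For $T$ large, the truncation error and $S_k$ are therefore both $O(n^{-\alpha-c})$. Their contribution to Proposition 3.1 is $o(v_n(r))$.

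Finally, $\gamma<\kappa<p+0.6$. So (5.6) and (5.7) contribute $O((\ell\delta_n)^\gamma\ell^{-\kappa})=O(v_n(r))$ to the bias term. The terms of order $\delta_n^\kappa$ are smaller. This proves all the $\mathbb L_r$ upper bounds, and the pointwise bound follows from the case $r=\infty$. ∎

### 5.3. Proof of the lower bounds in Theorem 3.1

Put $H=\lceil\ell\rceil$. The following lemma is proved in Section 5.5.

**Lemma 5.3.** *For large $H$ there are probability measures $\mu_0,\mu_1$ on $[-1,1]$ with the same first $H$ moments, such that*
$$\int|x|\,d(\mu_1-\mu_0)\ge c/H,\qquad \int|x|^p\,d\mu_b\le C_pH^{-p}\quad(b=0,1;\ 1\le p<\infty).$$

#### 5.3.1. The priors

Let $f_0$ be as in the definition of admissibility, equal to $\nu$ on a dyadic cube $Q_0$. For the $\mathbb L_r$ losses take $f_0\equiv1$ and $\nu=1$.

Fix a nonzero $\psi\in C_c^\infty((0,1)^d)$ with $\int\psi=0$ and $|\psi|\le1$. Let $\psi_Q$ be its copy on the dyadic cube $Q$, with the same supremum norm. Put
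$$a_j=c_0(2^{jd}\ell/n)^{1/2},\qquad \sigma_j=a_j/H,\qquad 2ec_0^2/\nu=e^{-6}.$$

For each $j$ in a set $\mathcal J$ of levels, choose a family $\mathcal Q_j$ of $N_j$ cubes of level $j$. All the chosen cubes are disjoint and contained in $Q_0$. Put $w_j=N_j2^{-jd}$. We require
$$a_j\le\tfrac12\min(\nu,R-\nu),\qquad 2^{jd}\le n,\qquad N_j\ge n^c.\tag{5.8}$$
For a small constant $c_*$, we also require
$$\big\|(2^{js}\sigma_jw_j^{1/p})_{j\in\mathcal J}\big\|_{\ell_q}\le c_*\ \text{ if }p<\infty,\qquad \big\|(2^{js}a_j)_{j\in\mathcal J}\big\|_{\ell_q}\le c_*\ \text{ if }p=\infty.\tag{5.9}$$

Draw independent fair bits $b_j$. Given these, draw independent $\xi_Q\sim\mu_{b_j}$ for $Q\in\mathcal Q_j$. Set
$$f=f_0+\sum_{j\in\mathcal J}g_j,\qquad g_j=a_j\sum_{Q\in\mathcal Q_j}\xi_Q\psi_Q.$$
This is always a density bounded by $R$.

Put $A_j=a_j(2^{-jd}\sum_Q|\xi_Q|^p)^{1/p}$, or $A_j=a_j$ if $p=\infty$. Disjointness of the supports gives
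$$\mathrm{mod}(g_j,h)_p\le C\min(1,2^jh)^{\lfloor s\rfloor+1}A_j.$$
Young's convolution inequality in $\ell_q$ then yields $|f-f_0|_{s,p,q}\le C\|(2^{js}A_j)\|_{\ell_q}$.

For $p<\infty$, Lemma 5.3 and Hoeffding's inequality show that $A_j\le C\sigma_jw_j^{1/p}$ for all $j$, outside an event of probability $O(e^{-n^{c}})$. By (5.9), $f\in\mathcal F$ outside that event.

We may assume that estimators take values in $[0,1]$. An estimator based on $n$ observations can be applied to a Poisson process of intensity $2nf$, at an extra cost $O(e^{-cn})$. Up to negligible terms, it therefore suffices to bound the Bayes risk in this Poisson model.

#### 5.3.2. The Bayes risk

Fix $j\in\mathcal J$ and condition on the coefficients of the other levels.

On a cube $Q\in\mathcal Q_j$, the likelihood ratio with respect to $f_0$ is $Z_\xi=\prod_X(1+a_j\xi\psi_Q(X)/\nu)$. Under $f_0$,
$$EZ_\xi Z_{\xi'}=e^{\zeta\xi\xi'},\qquad \zeta=2n2^{-jd}a_j^2\|\psi\|_2^2/\nu\le e^{-7}H .$$
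Since the first $H$ moments agree,
$$E\Big(\int Z_\xi\,d(\mu_1-\mu_0)\Big)^2\le4\sum_{m>H}\frac{\zeta^m}{m!}\le4\sum_{m>H}e^{-6m}\le4n^{-6}.$$
There are at most $n$ cubes. Hence the laws of the data under $b_j=0$ and $b_j=1$ are within $n^{-2}$ in total variation.

The part of $\mathcal E(\nu+y)$ that depends on level $j$ is
$$2^{-jd}\sum_{Q\in\mathcal Q_j}h_y(a_j\xi_Q),\qquad h_y(x)=\int(x\psi-y)_+.$$
We have $h_0(x)=|x|\,\|\psi\|_1/2$ and $|h_y-h_0|\le|y|$. By Lemma 5.3, the means $m_0,m_1$ of $\mathcal E(\nu+y)$ under the two values of $b_j$ satisfy
$$|m_1-m_0|\ge w_j(c_1\sigma_j-2|y|).$$
Under either value, its standard deviation is at most $2^{-jd}N_j^{1/2}a_j=w_j\sigma_jH/\sqrt{N_j}=o(w_j\sigma_j)$.

By the two-point inequality, the Bayes risk is at least $\frac12|m_1-m_0|(1-n^{-2})-o(w_j\sigma_j)$. Consequently every estimator satisfies, under the prior,
$$E|\tilde{\mathcal E}(\nu+y)-\mathcal E(\nu+y)|\ge c\,w_j\sigma_j\qquad\text{for }|y|\le c_1\sigma_j/4.\tag{5.10}$$
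The intervals $(c_1\sigma_{j-1}/4,\ c_1\sigma_j/4]$ are disjoint and have length $\asymp\sigma_j$. For $r<\infty$, Minkowski's inequality therefore gives
$$E\|\tilde{\mathcal E}-\mathcal E\|_r\ge c\Big(\sum_{j\in\mathcal J}(w_j\sigma_j^\kappa)^r\Big)^{1/r}.\tag{5.11}$$

#### 5.3.3. Choice of the levels

Recall that $\sigma_j\asymp(2^{jd}/(n\ell))^{1/2}$.

*All cases.* Take a single level and all its cubes in $Q_0$, so that $w_j=|Q_0|$. Choose the largest $j$ allowed by (5.9). Then $2^{jd}\asymp(n\ell)^{d/(2s+d)}$ if $p<\infty$, and $2^{jd}\asymp(n/\ell)^{d/(2s+d)}$ if $p=\infty$. In both cases (5.8) holds and $\sigma_j\asymp\delta_n$. Now (5.10) gives the pointwise and uniform bounds, and (5.11) gives the bound $c\delta_n^\kappa$.

*The case $\gamma<\kappa$.* Take the largest $j$ with $a_j\le1/2\cdot\min(1,R-1)$. Then $2^{jd}\asymp n/\ell$ and $\sigma_j\asymp1/\ell$. Take $w_j\asymp(2^{-js}/\sigma_j)^p$, with a constant small enough for (5.9). Then $w_j\to0$ and $N_j\ge n^{1/2}$, since $\alpha<1/4$. Moreover,
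$$w_j\sigma_j^\kappa\asymp(\ell/n)^\alpha\ell^{p-\kappa}=v_n(r).$$

*The case $\gamma=\kappa$ with $q>pr$.* Fix $d/(2s+d)<t_1<t_2<1$. Let $\mathcal J$ consist of the levels with $n^{t_1}\le2^{jd}\le n^{t_2}$, of which there are $\asymp\ell$. Take
$$w_j\asymp(\ell^{-1/q}2^{-js}/\sigma_j)^p,$$
again with a small constant. Then $w_j\le n^{-c}$, so the cubes can be placed disjointly. Also $N_j\ge c\ell^{-p}2^{jd(1-\alpha)}$ with $\alpha\le1/4$, so (5.8) and (5.9) hold. Since $\gamma=\kappa$, we have $w_j\sigma_j^\kappa\asymp\ell^{-p/q}\delta_n^\kappa$ for every $j$. Thus (5.11) gives $c\,\delta_n^\kappa\ell^{1/r-p/q}$.

*The parametric term.* We have $\int_0^R\mathcal E=\frac12\int f^2$. Consider $f=1+t\psi$ with $t\in\{t_0,\ t_0+n^{-1/2}\}$, where $t_0>0$ is small and fixed. Both densities lie in $\mathcal F$, and the Kullback divergence between the two samples is bounded. The two values of $\int f^2$ differ by at least $cn^{-1/2}$, and hence so do the two curves in $\mathbb L_r$. Le Cam's two-point bound gives the lower bound $cn^{-1/2}$. ∎

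### 5.4. Proof of Theorem 4.1

Replace $W_K$ by
$$W_K(x)=\exp\Big(\int K(x,y)\,dY(y)-\frac1{2n}\int K(x,y)^2dy\Big).$$
For complex $K$, the Gaussian moment generating function gives
$$EW_K(x)=e^{Kf(x)},\qquad E|W_K(x)|^2=\exp\big(2\operatorname{Re}Kf(x)+n^{-1}\|K(x,\cdot)\|_2^2\big).$$
Distinct cubes are again independent. So the first part of Lemma 5.1 holds, with $1/n$ in place of $R/\bar n$.

Define $\hat\phi_k$ as in the regular case, with $p=r=\infty$. Sections 5.2.1–5.2.3 use only that part of the lemma, Lemma 5.2 and (2.2). They give
$$B_k\le C(k/\Omega)^{a'},\qquad S_k\le Ck^{1+\eta}n^{-1/2}\qquad(k\le N\asymp\Omega),$$
with $a'>1$. For $|u|\le R$,
$$|u|=\frac R2-\frac{4R}{\pi^2}\sum_{k\text{ odd}}\frac{\cos(\omega_ku)}{k^2}.$$
Estimate $\int\cos(\omega_kf)$ by $\operatorname{Re}\hat\phi_k$ clipped to $[-1,1]$, and by $0$ for $k>\sqrt n$. By Minkowski's inequality, the root mean squared error is at most
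$$C\Big(N^{-1}+\sum_{k\le N}k^{-2}(B_k+S_k)\Big)\le C\delta_n.$$

For the lower bound, use the single-level prior of Section 5.3.3 for $p=\infty$, with $f_0=0$ and $c_0$ small. Its realizations lie in $\mathcal H$ if $c_*$ is small. The Gaussian likelihood ratios satisfy $EZ_\xi Z_{\xi'}=e^{\zeta\xi\xi'}$ with $\zeta=n2^{-jd}a_j^2\|\psi\|_2^2\le e^{-7}H$. Also $\|f\|_1=2^{-jd}a_j\|\psi\|_1\sum_Q|\xi_Q|$. The argument of Section 5.3.2 then bounds the mean absolute error from below by $c\sigma_j\asymp\delta_n$. ∎

### 5.5. Proofs of the lemmas

#### 5.5.1. Proof of Lemma 5.1

For bounded complex $g$, we have $E\prod_{X\in\Pi}(1+g(X))=\exp(\bar n\int gf)$. Apply this with $g=K(x,\cdot)/\bar n$, and then with $1+g=|1+K(x,\cdot)/\bar n|^2$. We obtain $EW_K(x)=e^{Kf(x)}$ and $E|W_K(x)|^2\le V(K)$.

The restrictions of $W_K$ to distinct cubes of level $j$ are independent. Hence, for $g\in\mathbb L_2$,
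$$\mathrm{sd}\Big(\int W_Kg\Big)^2\le V(K)\sum_Q\Big(\int_Q|g|\Big)^2\le2^{-jd}V(K)\|g\|_2^2.\tag{5.12}$$
Taking $g=1$ proves the first part.

The operator $I-P_J$ is an orthogonal projection. Given $\Pi$, the variable $\hat C_{j,J}(z)$ therefore has mean $z\int W_{zP_j}(f-f_J)$, and variance at most $R|z|^2\|W_{zP_j}\|_2^2/\bar n$. To conclude, apply (5.12) with $g=f-f_J$, for which $\|g\|_2^2\le\|f\|_2^2\le R$. ∎

#### 5.5.2. Proof of Lemma 5.2

Express the Taylor coefficients by Cauchy's formula. Fubini's theorem gives the identity for the means.

The $l$-th coefficient of $G$ has modulus at most $\rho^{-l}\max_{|t|=\rho}|G|$. By Minkowski's inequality, the $l$-th coefficient of $\hat G$ has standard deviation at most $\rho^l\sup_{|t|=1/\rho}\mathrm{sd}(\hat G(t))$. Sum the first bound over $l>M$ and the second over $l\le M$. ∎

#### 5.5.3. Proof of Lemma 5.3

Fix a nonzero $\chi\ge0$ in $C_c^\infty((1,2))$, and put
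$$g(t)=\sum_{m\ge1}\chi(m/H)\cos(mt),\qquad |t|\le\pi.$$
Repeated summation by parts gives $|g(t)|\le C_AH(1+H|t|)^{-A}$ for every $A>0$. Hence $\|g\|_1\le C$ and $\int|t|^p|g|\le C_pH^{-p}$. Also $\|g\|_1\ge\pi\max_m\chi(m/H)\ge c$, and $\int g=0$.

Let $\mu_0$ and $\mu_1$ be the laws of $\sin t$ when $t$ has density $2g_+/\|g\|_1$ and $2g_-/\|g\|_1$ respectively. The bound on the $p$-th moments follows at once. All the frequencies of $g$ exceed $H$, so $g$ is orthogonal to $(\sin t)^m$ for $m\le H$. Thus the first $H$ moments agree.

Finally, $\int_{-\pi}^\pi|\sin t|\cos(mt)\,dt$ equals $-4/(m^2-1)$ for even $m$, and $0$ for odd $m$. Therefore
$$\int|x|\,d(\mu_1-\mu_0)=\frac2{\|g\|_1}\sum_{m\text{ even}}\frac{4\chi(m/H)}{m^2-1}\ge\frac cH.\qquad∎$$
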